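\documentclass{article}
\usepackage{amsmath,amssymb,amsfonts,latexsym}
\title{Dense Periodic Packings in the Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\def\qed{\hfill $\Box$ \bigskip}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\HH{\mathbb{H}}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}
\maketitle

\begin{abstract}
For every $n\geq 2$ and $r>0$ we construct a closed hyperbolic $n$-manifold in which disjoint embedded balls of radius $r$ fill at least a
$$
\frac{2^{-n}}{17\,n^{3/2}(1+r)^2}
$$
fraction of the volume. For fixed $r$ this improves exponentially on the published lower bounds, which are of order $(2\cosh r)^{-n+o(n)}$. The construction applies to arbitrary shapes: if the $1$-neighborhood of a bounded set in $\HH^n$ has volume $V$, then its congruent copies admit a periodic packing of density at least $c_n/\log^4(V+2)$.
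\end{abstract}

\section{Introduction}
This paper contains two results which say that the hyperbolic space can be packed much more efficiently than volume comparison suggests. By a \emph{periodic packing} of $\HH^n$ by a bounded open set $B$ we mean a family of disjoint congruent copies of $B$ which is lifted from finitely many disjoint embedded copies in a closed hyperbolic manifold. Its \emph{density} is the fraction of the volume of that manifold which the copies fill. Any such density is a lower bound for the optimal density defined by Bowen and Radin \cite{BR}.

A classical argument gives packings by balls $B_r$ of radius $r$. If no ball can be added, then the doubled balls cover, so the density is at least $\Vol(B_r)/\Vol(B_{2r})$. In the Euclidean space this is Minkowski's bound $2^{-n}$. In the hyperbolic space, with $r$ fixed, it is only $(2\cosh r)^{-n+o(n)}$. The best improvement we know of in the literature is due to Gil Fern\'andez, Kim, Liu and Pikhurko \cite{GKLP}, who gain a factor of order $n(r+\log n)$. In the other direction, Cohn and Zhao \cite{CZ} proved the upper bound $2^{-(0.599+o(1))n}$ for all radii. These bounds leave open whether the exponential rate deteriorates as the radius grows. Our first result shows that Minkowski's rate is attained at every radius, and by periodic packings.

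\begin{theorem} \label{balls}
For every $n\geq2$ and $r>0$ there is a periodic packing of $\HH^n$ by balls of radius $r$ whose density is at least
$$
\frac{2^{-n}}{17\,n\,(1+r)\,\min\{\cosh r,\ \sqrt n\,(1+r)\}}.
$$
\end{theorem}

\begin{remark}
The packing can be found in a finite cover of any prescribed closed hyperbolic manifold whose fundamental group has separable quasiconvex subgroups. By Agol's theorem \cite{A}, this includes every closed hyperbolic $3$-manifold.
\end{remark}

The second result concerns arbitrary shapes. For $A\subset\HH^n$, write $A_\epsilon$ for the set of points at distance less than $\epsilon$ from $A$. Benjamini and Eldan \cite{BE} proved that $A_\epsilon$ fills a definite fraction of its convex hull, however scattered $A$ may be. We show that, up to a logarithmic factor, disjoint copies of $A_\epsilon$ fill a definite fraction of the whole space.

\begin{theorem} \label{shapes}
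For every $n\geq 2$ and $\epsilon>0$ there is $c(n,\epsilon)>0$ with the following property. For every nonempty bounded $A\subset\HH^n$ there is a periodic packing by $A_\epsilon$ whose density is at least
$$
\frac{c(n,\epsilon)}{\log^4(\Vol(A_\epsilon)+2)}.
$$
\end{theorem}

\begin{remark}
The set $A$ need not be connected, and the bound does not involve its diameter. In $\RR^n$ the statement fails already for a sphere $A$ of large radius $R$. Disjoint copies of $A_1$ enclose disjoint balls, so their density is $O(1/R)$, a negative power of $\Vol(A_1)$.
\end{remark}

The theorems are proved in Sections 2 and 3 respectively, and both come from one inequality, Proposition \ref{main}. It replaces the volume of the doubled ball in the classical bound by the norm of the corresponding convolution operator on $L^2$, which is exponentially smaller. As in \cite{CJMS,GKLP}, we scatter copies of the body according to a Poisson process and look for an independent set in their intersection graph. We choose the intensity just below the reciprocal of the operator norm. The graph then has very large degrees, but after some vertices are discarded its components are trees of finite pieces, and each piece can be colored with few colors. These trees are quasi-isometrically embedded, which allows us to make the colorings consistent in a finite cover.

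Two ideas behind this come from elsewhere. The $L^2$ threshold is a familiar tool in nonamenable percolation, see \cite{H}. The use of separability to pass from a subgroup to a finite cover goes back to Scott \cite{S}. For periodic packings in dimension two, see \cite{B}.

We now fix the notation. Let $d$ be the hyperbolic distance and $o\in\HH^n$ a base point. Let $G$ be the group of orientation preserving isometries of $\HH^n$. It is unimodular, and we write $|\cdot|$ for its Haar measure, normalized so that $g\mapsto go$ pushes it forward to $\Vol$. All lattices are torsion free and cocompact. If $X\subset G$ is a union of $m$ orbits of a lattice $\Gamma$ acting on the left, its \emph{intensity} is $m/\Vol(\Gamma\backslash\HH^n)$. This does not change when $\Gamma$ is replaced by a subgroup of finite index. We put $\rho=(n-1)/2$ and $\log_2^+=\max\{\log_2,0\}$, and write $\kappa_n$ for the volume of the Euclidean unit ball in $\RR^n$.

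Three known results will be used.
\begin{enumerate}
\item[(F1)] \cite{BHW,HW}. For every $n\geq2$ there is a lattice $\Gamma<G$ in which every quasiconvex subgroup is \emph{separable}, that is, an intersection of subgroups of finite index. One may take a finite index subgroup of the group of $\ZZ[\sqrt2]$-automorphisms of the form $x_1^2+\dots+x_n^2-\sqrt2\,x_0^2$. A subgroup is quasiconvex exactly when it is finitely generated and its orbit map into $\HH^n$ is a quasi-isometric embedding.
\item[(F2)] The local-to-global principle for quasigeodesics \cite[Chapter 3]{CDP}. Given $D,a_0,b_0>0$ there are $L,a,b>0$ with the following property. Let $z_0,\dots,z_m\in\HH^n$ satisfy $d(z_i,z_{i+1})\leq D$ for all $i$, and $d(z_i,z_j)\geq a_0|i-j|-b_0$ whenever $|i-j|\leq L$. Then $d(z_0,z_m)\geq am-b$.
\item[(F3)] Mader's theorem \cite[Theorem 1.4.3]{D}. A finite graph of average degree at least $4k$, where $k\geq1$ is an integer, has a $(k+1)$-connected subgraph.
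\end{enumerate}

\section{Periodic ball packings attain Minkowski's rate}
Fix a lattice $\Gamma$ with the property in (F1). Let $S\subset G$ be a nonempty, open, relatively compact set with $S=S^{-1}$, and define an operator on $L^2(G)$ by
$$
T_Sf(x)=\int_S f(xs)\,ds.
$$
We call two distinct elements $x,y\in G$ \emph{adjacent} if $x^{-1}y\in S$. This turns every subset of $G$ into a graph, and left translations preserve adjacency. Most of the section is spent on the following statement.

\begin{proposition} \label{main}
Let $h\geq\|T_S\|$. There is a set $\Lambda\subset G$, invariant under a finite index subgroup $\Gamma'$ of $\Gamma$, which contains no two adjacent elements and has intensity at least
$$
\frac{1}{11\,h\,\big(3+\log_2^+(|S|/h)\big)}.
$$
\end{proposition}

To see the relation with packings, let $B\subset\HH^n$ be nonempty, bounded and open, and take
\begin{equation} \label{defS}
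S=\{g\in G:\ gB\cap B\neq\emptyset\}.
\end{equation}
The sets $xB$, $x\in\Lambda$, are then pairwise disjoint. Since $\Lambda$ is $\Gamma'$-invariant, each of them embeds in $\Gamma'\backslash\HH^n$. They form a periodic packing whose density is $\Vol(B)$ times the intensity of $\Lambda$.

A \emph{path of length $j$} is a sequence $x_0,\dots,x_j$ of distinct vertices in which consecutive terms are adjacent. It is \emph{returning} if $j\geq2$ and $x_j$ is adjacent to $x_0$. Thus the returning paths which start at a vertex are the oriented cycles through it.

The proof of the proposition has three steps. We first find a periodic graph with few cycles, all of whose paths are quasigeodesics. Next we color its finite subgraphs. Finally we assemble these colorings into a periodic one.

\begin{lemma} \label{graph}
There are a finite index subgroup $\Gamma_1<\Gamma$, a set $X\subset G$ consisting of finitely many $\Gamma_1$-orbits, and constants $a,b>0$ such that:
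\begin{enumerate}
\item[(i)] the intensity of $X$ is at least $3/(8h)$;
\item[(ii)] every path $x_0,\dots,x_j$ in $X$ satisfies $d(x_0o,x_jo)\geq aj-b$;
\item[(iii)] at most $4|S|/h$ returning paths in $X$ start at any given vertex.
\end{enumerate}
\end{lemma}
\textbf{Proof:}
Put $\lambda=1/(2h)$. Let $\Pi$ be a Poisson process on $G$ with intensity measure $\lambda|\cdot|$, fix $x\in G$, and consider the graph $\Pi\cup\{x\}$. For $U\subset G$ of finite measure and $j\geq1$, let $N_j(U)$ be the number of paths of length $j$ which start at $x$ and end in $xU$. By the Mecke formula \cite[Chapter 4]{LP},
\begin{equation} \label{count}
\begin{split}
\mathbb{E}N_j(U)&=\lambda^j\int_{S^j}\mathbf 1_U(s_1\cdots s_j)\,ds_1\cdots ds_j\\
&=\lambda^j\langle T_S^{\,j-1}\mathbf 1_U,\mathbf 1_S\rangle\ \leq\ \lambda\,2^{1-j}\sqrt{|S|\,|U|}.
\end{split}
\end{equation}
We use this twice. First take $U=S$ and sum over $j\geq2$. The expected number of returning paths from $x$ is at most $\lambda|S|=|S|/(2h)$. Hence, with probability at least $7/8$,
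\begin{enumerate}
\item[(a)] at most $4|S|/h$ returning paths start at $x$.
\end{enumerate}
Next take $U_j=\{g:\ d(o,go)\leq j/n\}$. Then $|U_j|\leq C_ne^{j}$ for some $C_n$. Since $\sqrt e<2$, (\ref{count}) shows that $\sum_j\mathbb{E}N_j(U_j)$ converges. Choose $j_0\geq1$ such that the sum over $j\geq j_0$ is at most $1/8$. Then, with probability at least $7/8$,
\begin{enumerate}
\item[(b)] every path $x=x_0,\dots,x_j$ satisfies $d(x_0o,x_jo)\geq (j-j_0)/n$.
\end{enumerate}

Let $D=\sup_{s\in S}d(o,so)$, and let $L,a,b$ be given by (F2) with $a_0=1/n$ and $b_0=j_0/n$. Increasing $L$ preserves (F2), so we may assume that
\begin{equation} \label{long}
aL-b>D.
\end{equation}
Call a vertex $x$ of a subset of $G$ \emph{good} if (a) and (b) hold when only paths of length at most $L$ are considered. This property depends only on the points in
$$
W_x=\{y\in G:\ d(xo,yo)\leq LD\},
$$
and $x$ is good in $\Pi\cup\{x\}$ with probability at least $3/4$.

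Only finitely many conjugacy classes in $\Gamma$ have translation length at most $2LD$. The trivial subgroup is separable, so there is a normal subgroup $\Gamma_1$ of finite index whose nontrivial elements move every point of $\HH^n$ by more than $2LD$. Each $W_x$ then injects into $\Gamma_1\backslash G$.

Take a Poisson process of intensity $\lambda$ on $\Gamma_1\backslash G$, and let $\Pi_1$ be its preimage in $G$. Inside $W_x$, the set $\Pi_1\cup\Gamma_1x$ has the same law as $\Pi\cup\{x\}$. By the Mecke formula on the quotient, the expected number of orbits of good vertices of $\Pi_1$ is at least $\frac34\lambda\Vol(\Gamma_1\backslash\HH^n)$. Fix a realization with finitely many orbits, at least this many of which are good, and let $X$ be its set of good vertices. Then (i) holds.

Consider a path in $X$. Each of its subpaths of length at most $L$ is a path in $\Pi_1$ starting at a good vertex, and so satisfies (b). Thus (F2) gives (ii). The endpoints of a returning path satisfy $d(x_0o,x_jo)\leq D$, so by (ii) and (\ref{long}) every returning path in $X$ has length less than $L$. Now (iii) follows from the goodness of the starting vertex.
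\qed

The second step is purely combinatorial.

\begin{lemma} \label{color}
Let $k\geq2$ be an integer. Suppose that in a finite graph fewer than $2^k$ returning paths start at each vertex. Then the graph has a proper coloring with $4k$ colors.
\end{lemma}
\textbf{Proof:}
If every nonempty subgraph has a vertex of degree less than $4k$, we color greedily. Otherwise (F3) gives a $(k+1)$-connected subgraph $F$. Its degrees are at least $k+1$, so from any vertex $x_0$ of $F$ there are at least $(k+1)!\geq2^k$ paths $x_0,\dots,x_k$ in $F$. Deleting $x_1,\dots,x_{k-1}$ leaves $F$ connected, so $x_k$ can be joined back to $x_0$ avoiding these vertices. Each of the paths is therefore the initial segment of a returning path. This gives at least $2^k$ returning paths from $x_0$, a contradiction.
\qed

In the third step we pass to a further finite cover.

\begin{lemma} \label{periodic}
Let $X$ be as in Lemma \ref{graph}, and suppose that every finite subgraph of $X$ has a proper coloring with $q$ colors. Then $X$ has a proper coloring with $q$ colors which is invariant under a finite index subgroup $\Gamma'$ of $\Gamma_1$.
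\end{lemma}
\textbf{Proof:}
The relation of being equal or lying on a common cycle is an equivalence relation on the edges of a graph. Its classes, together with their endpoints, are called \emph{blocks}. By (iii), every edge of $X$ lies on finitely many cycles, so all blocks are finite. The group $\Gamma_1$ acts freely on the vertices, so the stabilizer of a block is finite. It is then trivial, because $\Gamma_1$ is torsion free.

Choose a proper coloring by $\ZZ/q\ZZ$ of one block in each $\Gamma_1$-orbit of blocks, and transport it to the rest of the orbit. Each block $F$ receives a coloring $c_F$, although two blocks may disagree at a common vertex. For an oriented edge $(x,y)$ in the block $F$, define
$$
\alpha(x,y)=c_F(y)-c_F(x)\ \in\ \ZZ/q\ZZ.
$$
The function $\alpha$ is antisymmetric, $\Gamma_1$-invariant and nowhere zero. Every cycle lies in a single block, so $\alpha$ sums to zero along every cycle, and hence along every closed walk. On each connected component $C$ of $X$ there is therefore a function $c_C:C\to\ZZ/q\ZZ$, unique up to an additive constant, such that
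$$
c_C(y)-c_C(x)=\alpha(x,y)
$$
on all edges. It is a proper coloring of $C$.

Let $H_C$ be the stabilizer of $C$ in $\Gamma_1$. For $\gamma\in H_C$, the difference
$$
\phi_C(\gamma)=c_C(\gamma x)-c_C(x)
$$
does not depend on $x\in C$, and $\phi_C:H_C\to\ZZ/q\ZZ$ is a homomorphism. Its kernel $H'_C$ has finite index in $H_C$ and preserves $c_C$. By the invariance of $\alpha$,
\begin{equation} \label{conj}
H'_{gC}=gH'_Cg^{-1},\qquad g\in\Gamma_1.
\end{equation}

We claim that $H'_C$ is quasiconvex. The graph $C$ is connected and locally finite. Two of its vertices which lie in the same $\Gamma_1$-orbit lie in the same $H_C$-orbit, so $H'_C$ acts freely on $C$ with finitely many orbits. By the \v{S}varc--Milnor lemma, $H'_C$ is finitely generated and its orbit map into $C$ is a quasi-isometry. The map $x\mapsto xo$ from $C$ to $\HH^n$ is equivariant and Lipschitz. Applying (ii) to shortest paths shows that it is a quasi-isometric embedding. This proves the claim.

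By (F1), some finite index subgroup $\Gamma_C<\Gamma_1$ contains $H'_C$ and misses a representative of each of the finitely many other cosets of $H'_C$ in $H_C$. Then $\Gamma_C\cap H_C=H'_C$. Let $C_1,\dots,C_m$ represent the $\Gamma_1$-orbits of components, and let $\Gamma'$ be a finite index normal subgroup of $\Gamma_1$ contained in all the $\Gamma_{C_i}$. By normality and (\ref{conj}),
$$
\Gamma'\cap H_C\subset H'_C\qquad\text{for every component }C.
$$
Pick one component $C$ in each $\Gamma'$-orbit of components, and give the vertex $\gamma x$ the color $c_C(x)$, for $x\in C$ and $\gamma\in\Gamma'$. The last inclusion shows that this is well defined. The resulting coloring is proper and $\Gamma'$-invariant.
\qed

\noindent\textbf{Proof of Proposition \ref{main}:}
Let $k=\lfloor 3+\log_2^+(|S|/h)\rfloor$, so that $2^k>4|S|/h$. By the three lemmas, $X$ has a proper $\Gamma'$-invariant coloring with $4k$ colors. Let $\Lambda$ be a color class containing the largest number of $\Gamma'$-orbits. Its intensity is at least
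$$
\frac{3}{8h}\cdot\frac1{4k}\geq\frac1{11\,hk}.
$$
\qed

It remains to estimate the operator norm when $B=B_r$ is the open ball of radius $r$ about $o$. In this case (\ref{defS}) becomes $S=\{g:\ d(o,go)<2r\}$.

\begin{lemma} \label{norm}
For this $S$, both $T_S$ and the operator on $L^2(\HH^n)$ with kernel $\mathbf 1_{\{d(z,w)<2r\}}$ have norm at most
\begin{equation} \label{hr}
h(r)=2^n\kappa_{n-1}\int_{-r}^{r}(\sinh^2r-\sinh^2t)^{\rho}\,dt.
\end{equation}
Moreover,
$$
h(r)\leq 2^n\min\{\cosh r,\ \sqrt n\,(1+r)\}\,\Vol(B_r).
$$
\end{lemma}
\textbf{Proof:}
Use the half-space model, with coordinates $(\xi,y)\in\RR^{n-1}\times(0,\infty)$, volume element $y^{-n}d\xi\,dy$, and $o=(0,1)$. Writing $y=e^{2t}$, the ball $B_{2r}$ is given by
$$
|\xi|^2<y\,(2\cosh 2r-2\cosh 2t)=4y\,(\sinh^2r-\sinh^2t).
$$
Integrating first in $\xi$, and using $2\rho=n-1$, we get
$$
\int_{B_{2r}}y^\rho\,d\Vol=h(r).
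$$
Horizontal translations and dilations act transitively by isometries, and multiply $y^\rho$ by constants. So the integral of $y^\rho$ over the ball of radius $2r$ about any point $z$ equals $h(r)\,y(z)^\rho$. Both operators thus have a positive eigenfunction with eigenvalue $h(r)$, namely $x\mapsto y(xo)^\rho$ and $y^\rho$. Their kernels are symmetric and nonnegative, so the Schur test bounds their norms by $h(r)$.

For the second assertion, note that
$$
\Vol(B_r)=n\kappa_n\int_0^r\sinh^{n-1}t\,dt\ \geq\ \frac{\kappa_n\sinh^nr}{\cosh r}.
$$
The substitution $s=\sinh t$ in (\ref{hr}), for which $dt\leq ds$, gives
$$
h(r)\leq2^n\kappa_n\sinh^nr\leq 2^n\cosh r\,\Vol(B_r).
$$
Bounding the integrand in (\ref{hr}) by its maximum gives
$$
h(r)\leq 2^n\kappa_{n-1}\,2r\sinh^{n-1}r\leq 2^n\,\frac{2\kappa_{n-1}}{\kappa_n}\,r\coth r\,\Vol(B_r).
$$
Finally, $r\coth r\leq1+r$ and $\kappa_{n-1}/\kappa_n\leq\sqrt{(n+1)/(2\pi)}\leq\sqrt n/2$.
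\qed

\noindent\textbf{Proof of Theorem \ref{balls}:}
Let $\mu=\min\{\cosh r,\sqrt n(1+r)\}\geq1$, and apply Proposition \ref{main} with $h=2^n\mu\Vol(B_r)$. Since $\sinh 2t=2\sinh t\cosh t$,
$$
|S|=\Vol(B_{2r})\leq 2^n\cosh^{n-1}r\,\Vol(B_r).
$$
Consequently,
$$
3+\log_2^+(|S|/h)\leq 3+(n-1)\log_2\cosh r\leq \tfrac32\,n(1+r).
$$
The density of the resulting packing is at least
$$
\frac{\Vol(B_r)}{11\,h\cdot\frac32n(1+r)}\geq\frac{2^{-n}}{17\,n(1+r)\,\mu}.
$$
\qed

Some comments on the scope of the argument follow.

\begin{remark}
Proposition \ref{main} resembles Wilf's bound \cite{W}, by which the chromatic number of a finite graph exceeds its largest eigenvalue by at most one. Applied to a finite quotient of $X$, that bound gives nothing beyond the average degree. The gain here comes from using the norm on $L^2(G)$, and from choosing the cover after the coloring. In an amenable group $\|T_S\|=|S|$, so the method does not improve Euclidean packings.
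\end{remark}

\begin{remark}
Theorem \ref{balls} does not determine the optimal exponential rate, which is unknown in the Euclidean space as well. For very small radii, such as $r\leq n^{-1/2}$, the bound of \cite{GKLP} is better than ours by a polynomial factor. We have made no attempt to bound the degree of the cover, and we do not know whether a density of $2^{-n+o(n)}$ can be reached with a single ball in the manifold.
\end{remark}

\section{Periodic packings by an arbitrary thickened set}
In this section $C$ denotes constants which depend only on $n$ and $\epsilon$. Let $\varphi(t)$ be the mean of $y^\rho$ over the sphere of radius $t$ about $o$, that is,
$$
\varphi(t)=\frac{\int_0^\pi(\cosh t-\sinh t\cos\theta)^{-\rho}\sin^{n-2}\theta\,d\theta}{\int_0^\pi\sin^{n-2}\theta\,d\theta}.
$$
For $t\geq1$ the expression in parentheses is at least a constant times $e^t(e^{-2t}+\theta^2)$. This gives the standard estimate
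\begin{equation} \label{spherical}
\varphi(t)\leq C(1+t)e^{-\rho t}.
\end{equation}
The next lemma is an elementary instance of the Kunze--Stein phenomenon \cite{C}.

\begin{lemma} \label{overlap}
Let $E\subset\HH^n$ be a bounded measurable set of volume $V$. The operator on $L^2(G)$ with kernel $\Vol(xE\cap x'E)$ has norm at most $CV\log^3(V+2)$.
\end{lemma}
\textbf{Proof:}
Define $R:L^2(G)\to L^2(\HH^n)$ by
$$
Rf(z)=\int_G f(x)\mathbf 1_{xE}(z)\,dx.
$$
Its kernel has integral $V$ in each variable, so $R$ is bounded. The operator in the lemma is $R^*R$, and has the same norm as $RR^*$. The kernel of $RR^*$ is
$$
K(z,w)=|\{x\in G:\ z,w\in xE\}|.
$$
It is $G$-invariant, and so depends only on $d(z,w)$. The Schur test with $y^\rho$, as in Lemma \ref{norm}, gives
$$
\|RR^*\|\leq\int_{\HH^n}K(o,w)\,\varphi(d(o,w))\,dw=\int_E\int_E\varphi(d(z,w))\,dz\,dw.
$$
For the equality, insert the definition of $K$, replace $w$ by $xw$, and use the fact that $x\mapsto x^{-1}o$ pushes Haar measure forward to $\Vol$.

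For an integer $j\geq1$, let $P_j$ be the measure of the set of pairs in $E\times E$ at distance less than $j$. Clearly $P_j\leq V^2$. By Lemma \ref{norm}, we also have $P_j\leq h(j/2)V\leq Cje^{\rho j}V$. Put $J=\lceil\frac2\rho\log(V+2)\rceil$. By (\ref{spherical}), the double integral is at most
$$
C\sum_{j\geq1}je^{-\rho j}P_j\leq CV\sum_{j\leq J}j^2+CV^2\sum_{j>J}je^{-\rho j}\leq CVJ^3+CV^2e^{-\rho J/2}.
$$
This is at most $CV\log^3(V+2)$.
\qed

\noindent\textbf{Proof of Theorem \ref{shapes}:}
Let $B=A_\epsilon$ and $E=A_{2\epsilon}$, put $V=\Vol(E)$, and define $S$ by (\ref{defS}). Take a maximal $\epsilon$-separated subset of $A$. The balls of radius $\epsilon/2$ about its points are disjoint and lie in $B$, while those of radius $3\epsilon$ cover $E$. Hence
\begin{equation} \label{compare}
\Vol(B)\leq V\leq C\Vol(B).
\end{equation}
If $z\in gB\cap B$, then the ball of radius $\epsilon$ about $z$ lies in $gE\cap E$. Therefore
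$$
\mathbf 1_S(g)\leq C\Vol(gE\cap E),\qquad g\in G.
$$
Integrating over $G$ gives $|S|\leq CV^2$. The same inequality bounds the kernel of $T_S$ by $C$ times the kernel in Lemma \ref{overlap}. We may thus apply Proposition \ref{main} with $h=CV\log^3(V+2)$, and then
$$
3+\log_2^+(|S|/h)\leq C\log(V+2).
$$
We obtain a periodic packing by $B$ of density at least
$$
\frac{\Vol(B)}{CV\log^4(V+2)},
$$
and (\ref{compare}) completes the proof.
\qed

\begin{remark}
We do not expect the exponent $4$ to be optimal. It is natural to ask whether the logarithm can be removed altogether, so that all sets $A_\epsilon$ pack with a density bounded below in terms of $n$ and $\epsilon$ alone. This would be the exact analogue, for packings, of the convex hull inequality of \cite{BE}.
\end{remark}

\end{document}
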